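# Stable solutions are bounded up to the boundary without convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that stable solutions of the Dirichlet problem for $-\Delta u=f(u)$ satisfy $\|u\|_{L^\infty}\le C\|u\|_{L^1}$ in every bounded $C^1$ domain of dimension $n\le 9$, assuming only $f\ge0$. This answers a question of Cabré. For $n\le4$ the estimate holds in every Lipschitz domain. We also remove the convexity of $f$ from the boundary Hölder and energy estimates of Cabré, Figalli, Ros-Oton and Serra. The energy estimate is proved in all Lipschitz domains and all dimensions.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded domain and let $f\in C^1(\mathbb R)$. A *stable solution* is a function $u\in C^2(\Omega)\cap C(\overline\Omega)$ such that
$$-\Delta u=f(u),\quad u\ge0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,$$
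and $\int f'(u)\xi^2\le\int|\nabla\xi|^2$ for all Lipschitz $\xi$ with compact support in $\Omega$.

### Known results

Cabré, Figalli, Ros-Oton and Serra [CFRS] answered questions of Brezis and of Brezis–Vázquez [BV] by proving
$$\|\nabla u\|_{L^{2+\gamma}(\Omega)}\le C\|u\|_{L^1(\Omega)}\ \ (\text{all }n),\qquad \|u\|_{C^\alpha(\overline\Omega)}\le C\|u\|_{L^1(\Omega)}\ \ (n\le9).\tag{1.1}$$
They assume that $\Omega$ is $C^3$ and that $f$ is **nonnegative, nondecreasing and convex**. Erneta [E] extended (1.1) to $C^{1,1}$ domains under the same assumptions on $f$. The restriction $n\le9$ is necessary even for boundedness.

Without convexity of $f$, global bounds were known in convex domains [CFRS, Corollary 1.4], in smooth planar domains (see [C1]), and under other structural conditions on $f$ [A, K]. Cabré [C1, Open Problem 2] asked whether, in nonconvex domains with $n\ge3$, there is a boundary $L^\infty$ estimate for all nonnegative $f$, preferably in terms of $\|u\|_{L^1}$. His 2026 survey [C4, §3.5.5] records that it is not known whether the three hypotheses on $f$ can be relaxed.

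Huang, Zhou and Zou [HZZ] recently removed the sign condition from the *interior* theory. They announce a forthcoming paper on boundary regularity, which I have not seen.

### New results

Call $\Omega$ *$L$-Lipschitz* if there is $r_0>0$ with the following property. For each boundary point there are orthonormal coordinates centred there in which
$$\Omega\cap B_{r_0}=\{x_n>g(x')\}\cap B_{r_0},\qquad g(0)=0,\quad \operatorname{Lip}g\le L.$$
A bounded $C^1$ domain is $L$-Lipschitz for every $L>0$. In the theorems, $C$ depends only on $\Omega$, and $\varepsilon_n,\alpha,\gamma>0$ depend only on $n$. Hypotheses on $f$ refer to $[0,\infty)$.

**Theorem A.** *Let $\Omega$ be a bounded $L$-Lipschitz domain. Assume either*

*(i) $n\le9$ and $L\le\varepsilon_n$, or*

*(ii) $n\le4$ and $L$ is arbitrary.*

*If $f\ge-K$ for some $K\ge0$, then every stable solution satisfies*
$$\|u\|_{L^\infty(\Omega)}\le C\big(\|u\|_{L^1(\Omega)}+K\big).$$

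**Theorem B.** *In case (i), if $f$ is nonnegative and nondecreasing, then $\|u\|_{C^\alpha(\overline\Omega)}\le C\|u\|_{L^1(\Omega)}$.*

**Theorem C.** *Let $\Omega$ be any bounded Lipschitz domain, in any dimension. Let $f\ge0$ and $F(t)=\int_0^tf$. Then every stable solution satisfies*
$$\|\nabla u\|_{L^{2+\gamma}(\Omega)}\le C\Big(\|u\|_{L^1(\Omega)}+F\big(C\|u\|_{L^1(\Omega)}\big)^{1/2}\Big).$$
*If $f$ is nondecreasing, the second term can be omitted.*

Suppose that $f(0)>0$, $f'\ge0$ and $f(t)/t\to\infty$. The *extremal solution* $u^*$ is the increasing limit of the minimal solutions $u_\lambda$ of $-\Delta u=\lambda f(u)$, $u|_{\partial\Omega}=0$, as $\lambda$ tends to the supremum $\lambda^*$ of the parameters admitting a classical solution [D].

**Corollary D.** *For every such $f$, convex or not, $u^*\in W_0^{1,2+\gamma}(\Omega)$ in every bounded Lipschitz domain. In cases (i) and (ii), $u^*$ is bounded.*

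So convexity can be dropped from (1.1). Monotonicity cannot. To see this, take $f_j(t)=j(1-t)_+^2$, which is nonnegative and convex. The corresponding solutions satisfy $0\le u_j\le1$, and they are stable because $f_j'\le0$. For $\zeta\in C_c^\infty(\Omega)$ we have $j\int(1-u_j)^2\zeta=-\int u_j\Delta\zeta$, so $u_j\to1$ in $L^2$. Hence $(u_j)$ is neither bounded in $H^1_0$ nor equicontinuous on $\overline\Omega$.

I do not settle boundedness for large Lipschitz constants when $5\le n\le9$, or for $f$ unbounded below.

### Method

The starting point is an idea of Guo, Li and Zhang [GLZ], who study $-\Delta U=U^{-p}$ in Lipschitz domains, where explicit barriers are unavailable. They subtract $U$ from its rescaling $2^{2/(1+p)}U(x/2)$ in a cone. The difference is a subsolution that vanishes on the rough boundary. They estimate it and recover the growth of $U$ by summing over dyadic scales.

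We apply this scheme to translations and dilations that move the domain into itself. There is no comparison principle here, so we keep only the positive part of each difference and estimate it by stability. In the limit we obtain a subsolution $W$ of the linearized equation, which measures how far $u$ is from increasing into the domain. Since $W$ vanishes on the boundary, no curvature terms appear. It also vanishes in monotone boundary layers like those of the example above, where the full gradient cannot be controlled.

Several other ingredients are borrowed:

- Comparison with translates in Lipschitz epigraphs is classical [BCN].
- Lemma 2.3 is an anisotropic form of the Sternberg–Zumbrun inequality [SZ].
- The field $|\nabla u|\nabla u$ and the test function $|x|^{(2-n)/2}x\cdot\nabla u$, which we modify, come from [CFRS].
- The use of a Hardy inequality on level sets comes from [C2].

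Apart from standard linear theory, we use only the following interior result. It is [CFRS, Theorem 1.2] for $K=0$. For $K>0$ see [C3], or [HZZ, Theorems 1.1 and 1.2].

**Interior estimate.** *Let $u\in C^2(B_1)$ solve $-\Delta u=f(u)\ge-K$ and be stable in $B_1$. There are positive dimensional constants $C,\gamma_0,\alpha_0$ such that $C(\|u\|_{L^1(B_1)}+K)$ bounds $\|\nabla u\|_{L^{2+\gamma_0}(B_{1/2})}$ and, if $n\le9$, also $\|u\|_{C^{\alpha_0}(\overline B_{1/2})}$.*

## 2. The auxiliary subsolution

Let $D=\{x_n>g(x')\}$, where $g(0)=0$ and $\operatorname{Lip}g\le L$. Write $u\in\mathcal S(L,K)$ if:

- $u\in C(\overline B_1)\cap C^2(D\cap B_1)$ is nonnegative and vanishes outside $D$;
- $u$ solves $-\Delta u=f(u)$ and is stable in $D\cap B_1$, for some $f\ge-K$.

Derivatives of $u$ are extended by zero outside $D$, and $u_n=\partial_nu$. Testing the equation with $(u-\delta)_+\eta^2$ and letting $\delta\to0$ shows that $u\in H^1_{\rm loc}(B_1)$. A *cutoff* is a nonnegative Lipschitz function with compact support in $B_1$. **It need not vanish on $\partial D$.**

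Fix $0<b<a<1$ with $a\le(1+L^2)^{-1/2}$. In Sections 2 and 3, $C$ and $c$ depend only on $n,a,b$. Put
$$\Sigma_a=\{e\in S^{n-1}:e_n>0,\ |e'|\le a\}.$$
Then $D+te\subset D$ for $e\in\Sigma_a$ and $t>0$. Comparing angles with $e_n$ gives, for $p\in\mathbb R^n$,
$$(a|p|-p_n)_+\le\pi\max_{e\in\Sigma_a}(p\cdot e)_-,\qquad p_n\ge b|p|\ \Longrightarrow\ p\cdot e\ge0\ \text{ for all }e\in\Sigma_b.\tag{2.1}$$

Define $\phi\in C^2([-1,1])$ by $\phi''(s)=6(\min\{s,a-s\})_+$ and $\phi=0$ on $[a,1]$. This function is convex and nonincreasing. It is affine on $[-1,0]$ and equals $(a-s)^3$ on $[a/2,a]$. Set
$$\Psi(p)=|p|\,\phi(p_n/|p|),\qquad W=\Psi(\nabla u),\qquad E=\{u_n<b|\nabla u|\},$$
with $\Psi(0)=0$. Below, $\phi$ and its derivatives are evaluated at $s=u_n/|\nabla u|$. We have
$$W\le C|\nabla u|\ \text{ everywhere},\qquad |\nabla u|\le C\phi W\le CW\ \text{ on }E.\tag{2.2}$$

**Lemma 2.1.** *$W$ is continuous in $B_1$ and vanishes outside $D$.*

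*Proof.* For $e\in\Sigma_a$ and small $t>0$, consider
$$V(x)=t^{-1}\big(u(x)-u(x+te)\big)_+.$$
It is continuous and vanishes outside $D$. Where $V>0$, both $x$ and $x+te$ lie in $D$, so $-\Delta V\le MV$ with $M=\max_{[0,\max u]}|f'|$. Applying Kato's inequality to $(V-\delta)_+$ and letting $\delta\to0$ shows that this holds weakly in $B_{1-t}$.

Since $u\in H^1_{\rm loc}$, the functions $V$ are bounded in $L^2_{\rm loc}$, uniformly in $t$ and $e$. The local maximum principle and the boundary estimate under an exterior cone condition [GT, Chapter 8] give
$$V\le M'\operatorname{dist}(\cdot,\partial D)^\beta$$
locally in $B_1$, with $M',\beta>0$ independent of $t$ and $e$. Letting $t\to0$ gives the same bound for $(\partial_eu)_-$. By (2.1), $W\le C(a|\nabla u|-u_n)_+$ tends to zero at $\partial D$. ∎

The constant $M'$ depends on $f$ and $u$, but we use only the qualitative conclusion.

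**Lemma 2.2.** *Let $w\ge0$ be continuous in $B_1$ and vanish outside $D$. On $\{w>0\}$, suppose that $w\in C^1\cap W^{2,2}_{\rm loc}$ and that $\mathcal Lw:=\Delta w+f'(u)w$ is bounded below. Then $w\in H^1_{\rm loc}(B_1)$ and, for every cutoff $\eta$,*
$$\int_{\{w>0\}}w\,\mathcal Lw\,\eta^2\le\int w^2|\nabla\eta|^2.$$

*Proof.* Let $w_\delta=(w-\delta)_+$. Then $w_\delta\eta$ is Lipschitz with compact support in $\{w>0\}$. Integration by parts and stability give
$$0\le\int\big(|\nabla(w_\delta\eta)|^2-f'(u)w_\delta^2\eta^2\big)=\int\big(w_\delta^2|\nabla\eta|^2-w_\delta\,\mathcal Lw\,\eta^2+\delta f'(u)w_\delta\eta^2\big).$$
The identity bounds $w_\delta\eta$ in $H^1$. Now let $\delta\to0$. ∎

On the open set $U=\{W>0\}$ define
$$\nu=\frac{\nabla u}{|\nabla u|},\quad \Pi=I-\nu\otimes\nu,\quad\tau=\Pi e_n,\quad A=\phi\,|\Pi D^2u|+|\phi'|\,|D^2u\,\tau|.$$

**Lemma 2.3.** *We have $W\in H^1_{\rm loc}(B_1)$, and $\int_UA^2\eta^2\le C\int W^2|\nabla\eta|^2$ for every cutoff $\eta$.*

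*Proof.* At $p=\nabla u$,
$$D\Psi=\phi\nu+\phi'\tau,\qquad |p|D^2\Psi=(\phi-s\phi')\Pi+\phi''\,\tau\otimes\tau.$$
We have $u\in W^{3,q}_{\rm loc}(D\cap B_1)$ for all $q<\infty$, and $\Psi$ is homogeneous of degree one. Hence $\mathcal LW=\sum\Psi_{ij}u_{ik}u_{jk}$ on $U$, that is,
$$W\mathcal LW=\phi(\phi-s\phi')|\Pi D^2u|^2+\phi\phi''|D^2u\,\tau|^2.$$
For $s\le a/2$, both $\phi$ and $\phi-s\phi'$ are bounded below by positive constants, and $|D^2u\,\tau|\le|\Pi D^2u|$. For $a/2\le s<a$, we have $\phi-s\phi'\ge\phi$ and $\phi\phi''=\frac23(\phi')^2$. Thus $W\mathcal LW\ge cA^2$, and Lemma 2.2 applies. ∎

We will use the following form of the divergence theorem. Suppose $Y$ is locally Lipschitz in $U$ and vanishes outside a compact subset of $B_1$. If $|Y|/W^2$ is bounded and $\operatorname{div}Y\in L^1(U)$, then
$$\int_U\operatorname{div}Y=0.\tag{2.3}$$
Indeed, multiply $Y$ by $\min\{1,(W/\delta-1)_+\}$. The resulting error is at most a constant times $\delta\int_{\operatorname{supp}Y}|\nabla W|$, which tends to zero.

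## 3. Estimates in every dimension

Call $h:[0,\infty)\to[0,1]$ *admissible* if it is nondecreasing, Lipschitz and piecewise $C^1$. Inside integrals, $h$ and $h'$ mean $h(u)$ and $h'(u)$.

**Lemma 3.1.** *For admissible $h$ and every cutoff $\eta$,*
$$\int\Big(h'W^2|\nabla u|+(1-h)f_+(u)\phi W\Big)\eta^2\le C\|(1-h)W\eta\|_2\big(\|W\nabla\eta\|_2+K\|\eta\|_2\big).\tag{3.1}$$

*Proof.* Let $G=W^2\nu=\phi^2|\nabla u|\nabla u$. Use $\nabla s=D^2u\,\tau/|\nabla u|$ and $u_{\nu\nu}=\Delta u-\operatorname{tr}(\Pi D^2u)$ to obtain
$$\operatorname{div}G=-2f(u)\phi W-W\phi\operatorname{tr}(\Pi D^2u)+2W\phi'\,\nu\cdot D^2u\,\tau.$$
The last two terms are bounded in absolute value by $CWA$. Apply (2.3) to $(1-h(u))\eta^2G$, then use the Cauchy–Schwarz inequality and Lemma 2.3. ∎

**Lemma 3.2.** *Assume $u\le1$ and $K\le1$. Let $B=B_r(y)$ with $B_{2r}(y)\subset B_1$. For every admissible $h$,*
$$\int_B\Big(W^3+f_+(u)\phi W+h'W^2|\nabla u|\Big)\le Cr^{n-3}.\tag{3.2}$$
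*If moreover $h=1$ on $[2\sigma,\infty)$, then*
$$\int_{B\cap\{u<2\sigma\}}W^3\le C\sigma r^{n-3},\qquad\int_Bh'W^2|\nabla u|\le C\sigma^{1/3}r^{n-3}.\tag{3.3}$$

*Proof.* Rescale so that $r=1$. This does not increase $K$. We apply (3.1) several times, on balls shrinking from $B_2(y)$ to $B_1(y)$.

First take $h(t)=\min\{t,1\}$ and $\eta=\zeta^3$, with $0\le\zeta\le1$ a standard cutoff. This gives $\int W^3\zeta^6\le C\int W^2\zeta^4+C$, and Young's inequality bounds $\int W^3\zeta^6$. The right side of (3.1) is therefore bounded for all $h$, including $h=0$. This proves (3.2).

The choice $h(t)=\min\{t/(2\sigma),1\}$ gives the first bound in (3.3). If $h=1$ on $[2\sigma,\infty)$, it follows that $\|(1-h)W\eta\|_2\le C\sigma^{1/3}$. Then (3.1) gives the second bound. ∎

The next lemma converts estimates for $W$ into upper bounds for $u$.

**Lemma 3.3.** *Let $\Theta$ be nondecreasing, locally Lipschitz and piecewise $C^1$. Suppose $x\in D$ and $B_{2r}(x)\subset B_1$. If $S\subset B_{br/2}(x+re_n)$ has positive measure, then*
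$$\Theta(u(x))\le\frac1{|S|}\int_S\Theta(u)+\frac{Cr^n}{|S|}\int_{B_{2r}(x)}\frac{\Theta'(u)\phi W}{|x-y|^{n-1}}\,dy.$$

*Proof.* Each segment from $x$ to a point of $S$ has direction $e\in\Sigma_b$ and lies in $D\cap B_{2r}(x)$. By (2.1) and (2.2), $-\partial_e\Theta(u)\le C\Theta'(u)\phi W$ along it. Integrate along the segment, then integrate over $S$ in polar coordinates centred at $x$. ∎

We mostly take $r=1/8$, $x\in B_{b/32}$, and $S$ a subset of
$$B^*:=B_{b/32}(e_n/8).$$
The concentric ball of twice the radius is contained in $D$.

Finally we need Pohozaev identities that ignore low values of $u$. Let $h$ be admissible and vanish near $0$. Put
$$P=\int_0^uf(t)h(t)\,dt,\qquad T=h(u)\Big(\nabla u\otimes\nabla u-\tfrac12|\nabla u|^2I\Big)+PI.$$
The tensor $T$ vanishes near $\partial D$, and the equation gives $\operatorname{div}T=\frac12h'|\nabla u|^2\nabla u$. Thus, for Lipschitz vector fields $Y$ with compact support in $B_1$,
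$$\int T:DY=-\frac12\int h'|\nabla u|^2\,\nabla u\cdot Y.\tag{3.4}$$
With $Y=\xi e_n$, where $\xi$ is a cutoff, this is the Rellich identity
$$\int h'|\nabla u|^2u_n\,\xi=\int\Big((h|\nabla u|^2-2P)\,\partial_n\xi-2h\,u_n\nabla u\cdot\nabla\xi\Big).\tag{3.5}$$
By (2.2), $b|\nabla u|^3\le|\nabla u|^2u_n+CW^2|\nabla u|$. Consequently
$$\int h'|\nabla u|^3\xi\le C\int\big(h|\nabla u|^2+|P|\big)|\nabla\xi|+C\int h'W^2|\nabla u|\,\xi.\tag{3.6}$$

## 4. Nearly flat boundaries

In this section $B^*=B_{1/128}(e_n/8)$, corresponding to $b=1/4$.

**Proposition 4.1.** *Let $3\le n\le9$ and $\Lambda\ge0$. There are $\varepsilon,\sigma,\rho\in(0,1)$, depending only on $n$ and $\Lambda$, with the following property. Let $u\in\mathcal S(\varepsilon,1)$ and $u\le1$. Suppose that*
$$Q:=\int_\sigma^{\max\{u,\sigma\}}f_+(t)\,dt\le\Lambda$$
*on a subset of $B^*$ of measure at least $|B^*|/2$. Then $u(\ell e_n)\le\frac12$ for $0<\ell\le\rho$.*

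*Proof.* We will choose a large integer $J$, then a small $\kappa\in(0,1/10)$, then $\varepsilon$ and $\sigma\le1/16$, and finally $\rho$. Put $R=2^{J+2}$ and $N=n-2$. Constants $C$ depend only on $n$ and $\Lambda$. Constants $C_R$ and $C_{R,\kappa}$ may also depend on the indicated parameters. Fix
$$h(t)=\min\{1,(t-\sigma)_+/\sigma\}$$
and let $P$ be the corresponding function.

**Step 1: bounds at every scale.** Use Sections 2 and 3 with $a=1/2$ and $b=1/4$. By Lemma 3.3,
$$Q(x)\le\Lambda+C\int_{B_{1/2}}\frac{f_+(u)\phi W}{|x-y|^{n-1}}\,dy\qquad(x\in B_{1/128}).$$
Integrate over $B_r$, using $\int_{B_r}|x-y|^{1-n}dx\le Cr^n(r+|y|)^{1-n}$. Summing (3.2) over dyadic scales gives, for $r\le1/128$,
$$\int_{B_r}Q\le Cr^n+Cr^n\sum_{j\ge0}(2^jr)^{1-n}(2^jr)^{n-3}\le Cr^{n-2}.$$

For any admissible function vanishing on $[0,\sigma]$, the associated $P$ satisfies $|P|\le Q+1$. Apply (3.6) first with the admissible function $\min\{1,(t-\sigma)_+\}$ and $\xi=\zeta^3$, where $\zeta$ is a standard cutoff between $B_r$ and $B_{2r}$. By (3.2),
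$$\int_{\{u>\sigma\}}|\nabla u|^3\zeta^3\le\frac Cr\int_{\{u>\sigma\}}|\nabla u|^2\zeta^2+Cr^{n-3}.$$
Young's inequality gives $\int_{B_r\cap\{u>\sigma\}}|\nabla u|^3\le Cr^{n-3}$. Now apply (3.6) with our fixed $h$. For $r\le1/512$ we obtain
$$r^{2-n}\int_{B_r}\big(h|\nabla u|^2+|P|\big)+r^{3-n}\int_{B_r}(h+h')|\nabla u|^3\le C.\tag{4.1}$$
This constant does not depend on $\sigma$.

**Step 2: rescaling and error terms.** Suppose that $u(\ell e_n)>1/2$ for some $\ell\le\rho$. Replace $u(x)$ by $u(\ell(x-2\kappa e_n))$, and transform $D$, $f$ and $P$ accordingly. Take $\varepsilon\le\kappa/(2R)$ and $\rho$ small. Then:

- $u$ is defined in $B_{2R}$, and (4.1) holds for $1\le r\le R$;
- $f\ge-\ell^2$ and $P\ge-\ell^2$;
- $\{x_n>3\kappa\}\subset D\subset\{x_n>\kappa\}$ within $B_{2R}$;
- $u(x_0)>1/2$, where $x_0=(1+2\kappa)e_n$.

The interior estimate in $B_{1/2}(x_0)$ gives a dimensional $c_0\in(0,1/4)$ such that
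$$u\ge\tfrac14\quad\text{in }B_{c_0}(x_0).\tag{4.2}$$
The function $u+\ell^2(4R^2-|x|^2)$ is nonnegative and superharmonic in $B_{2R}\cap\{x_n>3\kappa\}$. By (4.2) and the mean value inequality along a chain of balls, it has a positive lower bound on $B_R\cap\{x_n\ge4\kappa\}$ that depends only on $n,R,\kappa$. Thus, for small $\sigma$ and $\rho$,
$$B_R\cap\{u\le2\sigma\}\subset\{x_n<4\kappa\}.\tag{4.3}$$

We now use Sections 2 and 3 a second time, with $\tilde b=(1-\kappa^2/R^2)^{1/2}$ and $\tilde a=(1+\tilde b)/2$. This is allowed when $\varepsilon$ is small. Denote the resulting objects by $\tilde W$ and $\tilde E$.

Let $z=-x\cdot\nabla u$. Its positive part is the limit of $(u(x)-u(\lambda x))_+/(\lambda-1)$ as $\lambda\downarrow1$. For $x\in D\cap B_R$ we have $x/|x|\in\Sigma_{\tilde b}$. So (2.1) and (2.2) give
$$z_+\le R|\nabla u|\mathbf 1_{\tilde E}\le C_{R,\kappa}\tilde W\quad\text{in }B_R.\tag{4.4}$$
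Outside $\tilde E$ we have $u_n\ge0$ and $|\nabla_{x'}u|\le(\kappa/R)|\nabla u|$. By (4.3), it follows that $|z|\le5\kappa|\nabla u|$ on $(B_R\cap\{u\le2\sigma\})\setminus\tilde E$.

Define
$$\mathcal E=\ell^2+\int_{B_R}\Big((1-h)z_+^2+h'|\nabla u|^2\big(|z|+(u_n)_-\big)\Big).$$
Use (4.1) outside $\tilde E$, and (3.3) for $\tilde W$ on $\tilde E$. This gives
$$\mathcal E\le\rho^2+C_R\,\kappa+C_{R,\kappa}\,\sigma^{1/3}.$$
Given $J$, we can therefore choose the remaining parameters so that $\mathcal E\le1$ and each term $C_R\mathcal E$ below is at most $1/J$.

**Step 3: dilations.** We have $\mathcal Lz=2f(u)$. By (4.4) and Lemma 2.1, Lemma 2.2 applies to $z_+$ in $B_R$. Hence
$$2\int f(u)z_+\eta^2\le\int z_+^2|\nabla\eta|^2.\tag{4.5}$$
From now on write $r=|x|$ and $u_r=x\cdot\nabla u/r$. For $1\le j\le J$ take
$$\zeta_j=\min\{1,(2-2^{-j}r)_+\},\qquad\eta=\max\{r,2\}^{-N/2}\zeta_j.$$
The function $z_+-hz=(1-h)z_++hz_-$ is nonnegative, and its integral over $B_R$ is at most $C_R$. Also $f\ge-\ell^2$ and $f(u)hz=-x\cdot\nabla P$. So (4.5) yields
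$$2\int P\operatorname{div}(x\eta^2)\le\int h\,r^2(\eta')^2u_r^2+C_R\mathcal E.\tag{4.6}$$
On the other hand, (3.4) with $Y=x\eta^2$ reads
$$2\int P\operatorname{div}(x\eta^2)=\int h\Big((N\eta^2+2r\eta\eta')|\nabla u|^2-4r\eta\eta'u_r^2\Big)+\int h'|\nabla u|^2z\eta^2.$$
Combining the two gives
$$\int h\Big((N\eta^2+2r\eta\eta')|\nabla u|^2-\big(4r\eta\eta'+r^2(\eta')^2\big)u_r^2\Big)\le C_R\mathcal E.$$
In $B_2$ the expression in the large parentheses equals $N2^{-N}|\nabla u|^2$. For $2<r<2^j$ it equals
$$\tfrac14(n-2)(10-n)\,r^{-N}u_r^2.$$
Both coefficients are positive because $3\le n\le9$. Put $\mathcal R_j=B_{2^{j+1}}\setminus B_{2^j}$ and $\mathcal D_j=2^{-jN}\int_{\mathcal R_j}h|\nabla u|^2$. We have shown that
$$\int_{B_2}h|\nabla u|^2+\int_{B_{2^j}\setminus B_2}h\,u_r^2\,r^{-N}\le C\mathcal D_j+C_R\mathcal E.\tag{4.7}$$

Take $j=J$. By (4.1), the right side of (4.7) is at most $C$. Insert this in (4.6). On $2<r<2^J$ we have $\operatorname{div}(x\eta^2)=2r^{-N}$, while the contributions of $B_2$ and $\mathcal R_J$ are bounded by (4.1). Since $|P|\le P+2\ell^2$, we obtain
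$$\int_{B_{2^J}\setminus B_2}\big(hu_r^2+|P|\big)r^{-N}\le C.$$
So there is $j\in\{1,\dots,J-1\}$ with
$$2^{-jN}\int_{\mathcal R_j}\big(hu_r^2+|P|\big)\le C/J.\tag{4.8}$$

**Step 4: translations.** For this $j$, apply (3.5) with $\xi=\zeta_j$. Its left side is at least $-\mathcal E$. By (4.1) and (4.8),
$$\int_{\mathcal R_j}h|\nabla u|^2\,\frac{x_n}{r}\le2^j\mathcal E+2\int_{\mathcal R_j}\big(|P|+h|\nabla u||u_r|\big)\le C\,2^{jN}J^{-1/2}.$$
The integrand on the left is nonnegative, since $x_n>0$ in $D\cap B_R$. For $0<\theta<1$, the set $\mathcal R_j\cap\{0<x_n<\theta r\}$ has measure at most $C\theta2^{jn}$. On that set use Hölder's inequality and the cubic bound in (4.1). This gives
$$\mathcal D_j\le C\theta^{-1}J^{-1/2}+C\theta^{1/3}.$$
With $\theta=J^{-3/8}$ we get $\mathcal D_j\le CJ^{-1/8}$. Then (4.7) gives
$$\int_{B_2}|\nabla(u-2\sigma)_+|^2\le CJ^{-1/8}.$$

However, $(u-2\sigma)_+$ vanishes on the lower half of $B_2$, and by (4.2) it is at least $1/8$ on $B_{c_0}(x_0)\subset B_2$. Poincaré's inequality bounds the last integral below by a positive dimensional constant. For $J=J(n,\Lambda)$ large, this is a contradiction. ∎

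## 5. Arbitrary Lipschitz boundaries in dimension four

Here we take $a=\frac12(1+L^2)^{-1/2}$ and $b=a/2$.

**Proposition 5.1.** *Let $n=4$, $u\in\mathcal S(L,1)$ and $u\le1$. There are $C,\beta>0$, depending only on $L$, such that*
$$u(x_0)\le Cr^{-4}\|u\|_{L^1(B_1)}+Cr^\beta\qquad(x_0\in D\cap B_{1/2},\ 0<r\le1/16).$$

*Proof.* Put $y=x-x_0$ and $\varrho=(|y|^2+\delta^2)^{1/2}$. On $U$ we have $W|D\nu|\le A$ and $|\Pi\nabla W|\le A$. Also
$$\operatorname{div}(\Pi y)=3-(y\cdot\nu)\operatorname{div}\nu-y\cdot(\nu\cdot\nabla)\nu,\qquad \Pi y\cdot\nabla\varrho^{-2}\ge-2\varrho^{-2}.$$
Therefore
$$\operatorname{div}\Big(W^2\eta^2\frac{\Pi y}{\varrho^2}\Big)\ge\frac{W^2\eta^2}{\varrho^2}-C\,\frac{W\eta}{\varrho}\big(A\eta+W|\nabla\eta|\big).$$
Apply (2.3) and Lemma 2.3, and let $\delta\to0$. We obtain
$$\int\frac{W^2\eta^2}{|y|^2}\le C\int W^2|\nabla\eta|^2.$$

Let $H(r)=\int_{B_r(x_0)}W^2|y|^{-2}$. Standard cutoffs give $H(r)\le C(H(2r)-H(r))$ for $r\le1/8$. Together with (3.2), they also give $H(1/8)\le C$. Thus $H(r)\le\frac C{C+1}H(2r)$, and iteration yields $H(r)\le Cr^{2\beta}$.

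By the Cauchy–Schwarz inequality on dyadic annuli,
$$\int_{B_{2r}(x_0)}W|y|^{-3}\le C\sum_{j\ge0}H(2^{1-j}r)^{1/2}\le Cr^\beta.$$
Now apply Lemma 3.3 with $\Theta(t)=t$ and $S=B_{br/2}(x_0+re_n)$. ∎

## 6. Proofs of the main results

Extend $u$ by zero and write $d(x)=\operatorname{dist}(x,\partial\Omega)$. After decreasing $r_0$, we may assume the following. Every $x_0\in\Omega$ with $d(x_0)<r_0$ has the form $te_n$, with $t\le\sqrt{1+L^2}\,d(x_0)$, in a boundary chart of radius $r_0$. To obtain this chart, recentre a nearby chart at the boundary point vertically below $x_0$.

Adding dummy variables to $x'$ preserves the class $\mathcal S(L,K)$, because stability can be applied slice by slice. We use this to pass from lower dimensions to $n=3$ or $n=4$.

Let $\varepsilon_n$ be the smaller of the values of $\varepsilon$ given by Proposition 4.1 for $\Lambda=0$ and for the constant $\Lambda_n$ defined in the proof of Theorem B. Set $\varepsilon_2=\varepsilon_3$.

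**Proof of Theorem A.** Let $M=\max u=u(x_0)$. We may assume $M>Kr_0^2$. If $d(x_0)$ is at least a fixed positive constant depending on $\Omega$, the interior estimate gives the result. Otherwise, use the chart above and set $v(x)=u(r_0x)/M$. Then $v\in\mathcal S(L,1)$, $v\le1$ and $v(\ell e_n)=1$, where $\ell$ is below any prescribed threshold depending on $\Omega$.

If $n\le4$, apply Proposition 5.1 with $r$ chosen so that $Cr^\beta\le1/2$. It gives $\|v\|_{L^1(B_1)}\ge c$.

If $5\le n\le9$ and $L\le\varepsilon_n$, the conclusion of Proposition 4.1 fails for $v$. Its hypothesis with $\Lambda=0$ must then fail too. Hence $v>\sigma$ on at least half of $B^*$, and again $\|v\|_{L^1(B_1)}\ge c$.

In both cases $M\le Cr_0^{-n}\|u\|_{L^1(\Omega)}$. ∎

**Proof of Theorem B.** Let $v\in\mathcal S(1,0)$ satisfy $v\le1$, with nondecreasing nonlinearity $\tilde f$. Testing the equation with a smooth cutoff supported in the double of $B^*$ gives $\int_{B^*}\tilde f(v)\le C(n)$. So there is a dimensional constant $\Lambda_n$ such that $\tilde f(v)\le\Lambda_n$ on at least half of $B^*$. By monotonicity, $Q\le\tilde f(v)\le\Lambda_n$ there, whatever the value of $\sigma$.

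Put $\omega(r)=\sup\{u(x):d(x)\le r\}$, and assume $u\not\equiv0$. Proposition 4.1 applies to $u(rx)/\omega(r)$ in every boundary chart, for all $r\le r_0$. It gives
$$\omega(\rho r/2)\le\tfrac12\,\omega(r).$$
Hence $u\le C\|u\|_\infty d^{\alpha_1}$ for a dimensional $\alpha_1>0$. Let $\alpha=\min\{\alpha_0,\alpha_1\}$. The rescaled interior estimate bounds the $C^\alpha$ seminorm of $u$ on each ball $B_{d(x)/2}(x)$ by $C\|u\|_\infty$. These two bounds give $\|u\|_{C^\alpha(\overline\Omega)}\le C\|u\|_\infty$. Theorem A finishes the proof. ∎

**Proof of Theorem C.** Take $a,b$ as in Section 5 and put $m=\|u\|_{L^1(\Omega)}$. Choose finitely many boundary charts, each rescaled to $B_1$, whose balls $B_{b/64}$ cover $\partial\Omega$.

In each chart, $F(u)\le\mu^2$ on at least half of $B^*$, where $\mu^2=F(Cm)$. This is Chebyshev's inequality. If $f$ is nondecreasing we may instead take $\mu=Cm$. Indeed, the equation gives $\int_{B^*}(u+f(u))\le Cm$, and $F(u)\le uf(u)$.

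We claim that, for some dimensional $q>2$,
$$\|\nabla u\|_{L^q(\Omega)}\le C\big(\|\nabla u\|_{L^2(\Omega)}+\mu\big).\tag{6.1}$$
The quantity in parentheses is finite. Dividing $u$ by it, and rescaling $f$ accordingly, we may assume that it equals $1$.

By (3.1), for every admissible $h$,
$$\int_{B_{1/2}}\big(h'W^2|\nabla u|+f(u)\phi W\big)\le C.$$
Lemma 3.3 with $\Theta=F$, integrated in $x$, gives $\int_{B_{b/32}}F(u)\le C$. Since $0\le P\le F(u)$, inequality (3.6) gives $\int_{B_{b/64}}h'|\nabla u|^3\le C$ whenever $h$ vanishes near $0$. Take $h(t)=1-(1+(t-\sigma)_+)^{-\theta}$ and let $\sigma\to0$. Then
$$\int_{B_{b/64}}\frac{|\nabla u|^3}{(1+u)^{1+\theta}}\le\frac C\theta.$$

Choose $\theta>0$ and $2<q<\min\{3,2+\gamma_0\}$ such that
$$p:=\frac{(1+\theta)q}{3-q}\le\frac{2n}{n-1}.$$
The Hölder and Sobolev inequalities give
$$\int_{B_{b/64}}|\nabla u|^q\le\Big(\frac C\theta\Big)^{q/3}\Big(\int_{B_{b/64}}(1+u)^p\Big)^{1-q/3}\le C.$$
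The interior estimate covers the rest of $\Omega$. This proves (6.1).

For the original $u$, Hölder's inequality and the interior estimate also give
$$\|\nabla u\|_{L^2(\Omega)}\le|\Omega\cap\{d<\delta\}|^{\frac12-\frac1q}\,\|\nabla u\|_{L^q(\Omega)}+C_\delta\,m.$$
Insert this in (6.1) and choose $\delta$ small. We obtain $\|\nabla u\|_{L^q(\Omega)}\le C(m+\mu)$. ∎

**Proof of Corollary D.** The minimal solutions $u_\lambda$ are stable. The usual argument needs no boundary regularity: otherwise, subtracting a small multiple of the first eigenfunction of the linearized operator on a suitable smooth subdomain would give a smaller nonnegative supersolution.

Let $\varphi_1>0$ be the first Dirichlet eigenfunction of $\Omega$. Then
$$\lambda_1\int u_\lambda\varphi_1=\lambda\int f(u_\lambda)\varphi_1.$$
By superlinearity, $\int u_\lambda\varphi_1$ is bounded for $\lambda^*/2\le\lambda<\lambda^*$. So $u_\lambda$ is bounded in $L^1_{\rm loc}(\Omega)$.

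Theorem C gives $\|u_\lambda\|_{L^2}\le C\|u_\lambda\|_{L^1}$. Therefore
$$\|u_\lambda\|_{L^1}\le C|\Omega\cap\{d<\delta\}|^{1/2}\|u_\lambda\|_{L^1}+C_{\delta,f}.$$
For small $\delta$ this bounds $u_\lambda$ in $L^1(\Omega)$. Apply Theorems A and C and let $\lambda\uparrow\lambda^*$. ∎
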